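\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\e}{\mathrm e}
\newcommand{\diff}{\mathrm d}
\newcommand{\CM}{\mathrm{CM}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\avg}{\operatorname{avg}}

\begin{document}
\title{Rough elastic contact and Archard's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an elastic half-space pressed without friction against a rigid
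Gaussian surface, which is self-affine with Hurst exponent $H$, $0<H<1$, down
to a short cutoff wavelength. The region of contact is the coincidence set of
an obstacle problem for the half-Laplacian. We show that Archard's law, the
proportionality of contact area and load, becomes exact as the cutoff is
removed. More precisely, the area is asymptotic to $\kappa_H$ times the load,
divided by the elastic modulus and the root mean square slope. The constant
$\kappa_H$ depends on $H$ alone, and not on the load, the size of the system,
or the long-wavelength part of the spectrum. The law holds locally and for
individual samples, in the sense of convergence in probability. We also show
that the distribution of the normalized contact pressure has a limit which
depends only on $H$, and that the tail of this limit is sub-Gaussian.
\end{abstract}

\maketitle

\section{Overview}

\subsection{Outline of the paper}
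Rough solids touch on a small fraction $A$ of their apparent area of contact.
The standard explanation of Amontons' law of friction requires $A$ to be
proportional to the applied pressure $t$, although for a single elastic sphere
the area grows like the power $\frac23$ of the load. Archard \cite{Ar} proposed
in 1957 that roughness on many scales restores proportionality. In present-day
terms, the problem is whether
\begin{equation}\label{eq-kappa}
\kappa:=\frac{E^*\sigma A}{t}
\end{equation}
tends to a constant, independent of the load, as the range of scales grows.
Here, $E^*$ is the contact modulus and $\sigma$ is the root mean square slope.

In Section \ref{sec-model}, we describe the standard model, a linearly elastic
half-space on a self-affine Gaussian surface, and state the answer: the limit
exists and depends only on the Hurst exponent (Theorem \ref{thm-area}). The
same is true of the whole distribution of the contact pressure (Theorem
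\ref{thm-law}).

In Section \ref{sec-obst}, we treat the contact problem as an obstacle problem,
and obtain a local stability estimate for the pressure. In Section
\ref{sec-oct}, we split the surface into octaves and reveal them one at a time,
as seen from a point chosen according to the pressure. Section \ref{sec-regen}
contains the main step. If the gap near the point is not too large, then the
next few octaves have a definite chance of forming a bump on which the pressure
forgets all the coarser scales. In Section \ref{sec-entr}, an entropy estimate
shows that at each scale, the gap is indeed unlikely to be large. The theorems
follow from a martingale argument in Section \ref{sec-proof}.

\subsection{Comments on earlier work}
Archard considered spheres covered by smaller spheres, with the scales
decoupled, and found exponents which approach $1$ as levels are added. A related
analysis of the Weierstrass profile is in \cite{CDBJ}. For random surfaces,
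Greenwood and Williamson \cite{GW} and Bush, Gibson, and Thomas \cite{BGT}
treated the summits as independent contacts, and the latter theory gives
$\kappa=\sqrt{2\pi}$ at vanishing load. Persson \cite{Pe} let the pressure
diffuse as the magnification increases, and obtained $\kappa=\sqrt{8/\pi}$.
These theories rest on uncontrolled approximations (cf. \cite{DPM}).

The full elastic problem has been studied numerically. Hyun, Pei, Molinari, and
Robbins \cite{HPMR} found a linear law, with $\kappa$ between the two values
above. They also found an exponential tail for the pressure, whereas
Campa\~n\'a and M\"user \cite{CM} found a Gaussian one. Prodanov, Dapp, and
M\"user \cite{PDM} extrapolated to $\kappa\approx2$, working under the
assumption that the thermodynamic and fractal limits exist and commute.
Yastrebov, Anciaux, and Molinari \cite{YAM} observed that $\kappa$ varies with
the load and decreases logarithmically with the breadth of the spectrum. Whether
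$\kappa$ settles to a constant is still under discussion; see \cite{Bu,Ko} for
two recent approximate theories. We know of no earlier proof that the limit
exists.

\subsection{Comments on the method}
The idea of following the pressure under increasing magnification is due to
Archard and Persson. What has to be added is control of the elastic coupling
between the scales. The weighted probability measure we use is the analogue of
the Peyri\`ere measure of a multiplicative cascade \cite{KP}, the stability
estimate is a local form of the $L^1$ contraction principle (cf. \cite{BS}), and
the regeneration step plays the part of Doeblin's condition for Markov chains.
For the Cameron--Martin formula, Gaussian concentration, and the Gaussian
Poincar\'e inequality, we refer to \cite{Bo}.

The proof gives neither the value of $\kappa_H$ nor a rate of convergence. It
does not cover the limit of vanishing load at a fixed range of scales, which is
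the regime of \cite{BGT}.

\section{The fractal limit of rough elastic contact}\label{sec-model}

\subsection{The contact problem}
Let $\T=\R^2/L\Z^2$, and let $\Lambda=(-\Delta)^{1/2}$ be the operator with
symbol $|k|$ on the dual lattice $(2\pi/L)\Z^2$. The rigid surface is the graph
of a smooth function $h$ on $\T$, the face of the elastic body is the graph of
$u$, and $t>0$ is the applied pressure. We choose units with $E^*=2$. The
\emph{gap} $g$ and the \emph{contact pressure} $p$ are determined by
\begin{equation}\label{eq-contact}
g:=u-h\ge0,\qquad p:=t+\Lambda u\ge0,\qquad pg=0.
\end{equation}
The solution $u$ is the unique minimizer of
$\int_\T(\frac12u\Lambda u+tu)$ subject to $u\ge h$ (cf. \cite{KS}). Its
harmonic extension, minus $t$ times the vertical coordinate, solves a Signorini
problem with a smooth obstacle. By Caffarelli's theorem \cite{Ca}, it is of
class $C^{1,\alpha}$ up to the boundary for some $\alpha>0$. In particular, $p$
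is continuous. Its mean value is $t$. We write
\[
K:=\{g=0\},\qquad f:=t+\Lambda h,\qquad\text{so that}\quad p=f+\Lambda g.
\]
Thus $K$ is the \emph{contact set}, and $f$ is the pressure which would
maintain full contact.

\subsection{Self-affine Gaussian surfaces}
Fix $H$ with $0<H<1$. We normalize the amplitude and the largest wave number to
$1$, and let $k_0$, with $2\pi/L\le k_0\le1$, be the wave number at which
self-affinity begins. The surface $h$ is the centered Gaussian field with
\[
\E[h(x)h(y)]=\frac1{L^2}\sum_{0<|k|\le1}S(k)\,\e^{\mathrm ik\cdot(x-y)},
\]
where $S$ is even, and
\begin{equation}\label{eq-spec}
S(k)=|k|^{-2-2H}\quad\text{for }|k|\ge k_0,\qquad
0\le S(k)\le|k|^{-2-2H}\quad\text{for }|k|<k_0.
\end{equation}
This allows a sharp cutoff at $k_0$ as well as a plateau. We put
\[
\sigma^2:=\E|\nabla h(0)|^2=\E|\Lambda h(0)|^2,\qquad A:=\Prob(0\in K).
\]
By stationarity, $A$ is the expected fraction of the area which is in contact.

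\begin{defn}
{\rm($\delta>0$)} The system $(L,k_0,S,t)$ is \emph{$\delta$-admissible} if
$\delta k_0^{1-H}\le t\le1$.
\end{defn}

The number $k_0^{1-H}$ is the slope of the longest self-affine waves. If the
physical load is kept fixed while the shortest wavelength tends to $0$, then in
our units $t/k_0^{1-H}$ is fixed and $t\to0$. So we define the \emph{fractal
limit} to be the limit $t\to0$, taken uniformly over the $\delta$-admissible
systems, where $\delta$ is arbitrary but fixed. In this limit $k_0\to0$,
$L\to+\infty$, and
\[
\sigma^2\to\sigma_H^2:=\frac1{4\pi^2}\int_{|k|\le1}|k|^{-2H}\diff k
=\frac1{4\pi(1-H)}.
\]

\subsection{Archard's law}

\begin{thm}\label{thm-area}
There is a number $\kappa_H$, $0<\kappa_H<+\infty$, which depends only on $H$,
such that in the fractal limit,
\[
\frac{E^*\sigma A}{t}\to\kappa_H.
\]
Moreover, for every continuous function $\chi$ on $\R^2/\Z^2$,
\begin{equation}\label{eq-local}
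\frac1{tL^2}\,\E\,\bigg|\int_\T\chi(x/L)\,
\big\{E^*\sigma1_K(x)-\kappa_H\,p(x)\big\}\,\diff x\bigg|\to0.
\end{equation}
\end{thm}

\begin{thm}\label{thm-law}
In the fractal limit, the law of $p(0)/\sigma$ given that $0\in K$ converges
weakly to a probability measure $\nu_H$ on $]0,+\infty[$, which depends only on
$H$. For some constant $C_H$,
\[
\nu_H\big(]s,+\infty[\big)\le\exp\big(-\tfrac12s^2+C_Hs\big),\qquad s>0.
\]
\end{thm}

We may also keep a single surface and increase the resolution. Let $h$ be the
Gaussian field on the torus of side $2\pi$ with $S(k)=|k|^{-2-2H}$ for all
$k\ne0$, let $h^\zeta$ be its part with $|k|\le\zeta$, and let $\sigma_\zeta$ be
the root mean square slope of $h^\zeta$. We add a macroscopic shape $w$, which
may be any real trigonometric polynomial.

\begin{cor}\label{cor-sample}
{\rm($0<t<+\infty$)} Let $K_\zeta$ and $p_\zeta$ be the contact set and the
pressure for the surface $w+h^\zeta$. There is a random measure $\mu$ such that,
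weakly in probability,
\[
p_\zeta\,\diff x\to\mu\quad\text{and}\quad
E^*\sigma_\zeta1_{K_\zeta}\diff x\to\kappa_H\,\mu\qquad
\text{as}\,\,\,\zeta\to+\infty.
\]
\end{cor}

\begin{rem}
(i) In the limit, the area of contact in a region is proportional to the load
which that region carries. The coefficient is not random, although the sample is
finite and $\mu$ depends on it.

\noindent(ii) The convergence in Theorem \ref{thm-area} is uniform in $L$, so
the order of the thermodynamic and fractal limits does not matter. We may also
let $k_0\to0$ first, with $t$ fixed. The resulting upper and lower limits of
\eqref{eq-kappa} then both tend to $\kappa_H$ as $t\to0$.

\noindent(iii) Theorem \ref{thm-law} excludes an exponential tail in this model.
\end{rem}

From now on, $C$ denotes positive constants which depend only on $H$ and
$\delta$.

\section{The obstacle problem. Local stability}\label{sec-obst}

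\subsection{The solution as an envelope}
In this section, $h$ is deterministic. We regard functions on $\T$ as periodic
functions on $\R^2$. The operator $P_r=\e^{-r\Lambda}$ is convolution with the
Poisson kernel, for which
\begin{equation}\label{eq-poisson}
P_r(x)=\frac{r}{2\pi(r^2+|x|^2)^{3/2}},\qquad
-\frac2rP_r(x)\le\partial_rP_r(x)\le\frac1rP_r(x).
\end{equation}
If $v$ and $\Lambda v$ are continuous on $\T$, then
\begin{equation}\label{eq-gen}
v-P_rv=\int_0^rP_s\Lambda v\,\diff s,\qquad\text{and}\qquad
\frac{v-P_rv}r\to\Lambda v\,\,\,\text{uniformly as}\,\,\,r\to0.
\end{equation}
The pressure is the equilibrium measure of mass $tL^2$ for the kernel of
$\Lambda^{-1}$ in the external field $-h$. As for the logarithmic kernel (cf.
\cite{HM}, Section 4), its potential is an envelope.

\begin{lem}\label{lem-env}
Suppose $v$ and $\Lambda v$ are continuous on $\T$, with $v\ge h$ and
$t+\Lambda v\ge0$. Then $u\le v$.
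\end{lem}

\begin{proof}
Suppose that $w=u-v$ has a positive maximum at $x$. Then $g(x)>0$, so $p(x)=0$
and $\Lambda w(x)\le0$. The quotient $(w(x)-P_rw(x))/r$ is nonnegative, and by
\eqref{eq-poisson} it increases as $r$ decreases. By \eqref{eq-gen} it vanishes,
so $w$ is a positive constant. Then $g>0$ and $p=0$ everywhere, which
contradicts $t>0$.
\end{proof}

\begin{cor}\label{cor-convex}
Fix $t$ and $x$. The map $h\mapsto u$ is increasing, and $1$-Lipschitz in the
supremum norm. The set $\{h:x\in K\}$ is convex, and $p(x)$ is a concave
function of $h$ on this set.
\end{cor}

\begin{proof}
The first assertion is immediate from Lemma \ref{lem-env}. The lemma, applied to
a convex combination of solutions, also shows that $u(y)$ is a convex function
of $h$ for each $y$. Hence $\{h:u(x)\le h(x)\}$ is convex. On this set, $p(x)$
is the limit of the concave functions $t+(h(x)-P_ru(x))/r$.
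\end{proof}

\subsection{Poisson averages}

\begin{lem}\label{lem-avg}
{\rm($r>0$)} We have $P_rp\le P_rf+\frac2rP_rg$ everywhere. For $x\in K$,
\[
p(x)\le f(x),\qquad P_rg(x)\le\int_0^rP_sf(x)\,\diff s.
\]
\end{lem}

\begin{proof}
The first inequality follows from $P_rp=P_rf-\partial_rP_rg$ and
\eqref{eq-poisson}. For $x\in K$, \eqref{eq-gen} gives $\Lambda g(x)\le0$ and
$P_rg(x)=\int_0^rP_s(f-p)(x)\,\diff s$.
\end{proof}

The next lemma says that where the gap is small, the pressure is determined by
the nearby values of $f$.

\begin{lem}\label{lem-stab}
Let $(f,g,p)$ and $(f',g',p')$ belong to two contact problems, whose loads and
periods may differ. Then
\[
P_r|p-p'|\le P_r|f-f'|+\frac1rP_r|g-g'|,\qquad r>0.
\]
If the periods agree, then $\int_\T|p-p'|\le\int_\T|f-f'|$.
\end{lem}

\begin{proof}
Put $w=g-g'$. Where $p>p'$ we have $g=0$, and so $w\le0$. Likewise, $w\ge0$
where $p<p'$. Hence there is a Borel function $\omega$ with values $\pm1$ such
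that $\omega(p-p')=|p-p'|$ and $\omega w=-|w|$. It follows that
\[
|p-p'|\le|f-f'|+\omega\Lambda w,\qquad
\omega\,\frac{w-P_sw}s\le\frac{P_s|w|-|w|}s .
\]
We apply $P_r$ to the second inequality and let $s\to0$. This gives
$P_r(\omega\Lambda w)\le\partial_rP_r|w|\le r^{-1}P_r|w|$. For the last
assertion, we integrate over $\T$ instead of applying $P_r$.
\end{proof}

\section{Octaves. The load-weighted measure}\label{sec-oct}

\subsection{Decomposition of the surface}
We fix a $\delta$-admissible system, and note that
\begin{equation}\label{eq-tL}
t\ge\delta L^{H-1}.
\end{equation}
For $m\ge0$, let $h_m$ be the part of $h$ with $2^{-m-1}<|k|\le2^{-m}$, and put
\[
f_m:=\Lambda h_m,\qquad r_m:=2^m,\qquad s_m:=r_m^{H-1}.
\]
The octave $h_m$ has wavelength of order $r_m$, height of order at most $r_m^H$,
and slope of order at most $s_m$. The octaves are independent, and $h_m=0$ for
$m\ge N$, where $2^{N-1}<L\le2^N$. We write
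\[
h_{<n}:=\sum_{m<n}h_m,\qquad f_{\ge n}:=t+\sum_{m\ge n}f_m,
\]
and let $\E_n$ denote integration over $h_{<n}$ with everything else kept fixed.
Let $n_*$ be the largest integer $n\ge0$ with $s_n\ge t$ and $r_n\le1/k_0$. Then
$n_*<N$, and by admissibility,
\begin{equation}\label{eq-nstar}
t\le s_{n_*}\le Ct.
\end{equation}
In particular, $n_*\to+\infty$ in the fractal limit. We measure the size of an
octave near a point $x$ by
\[
X_m(x):=r_m^{-H}\sup_{y\in\R^2}
\frac{|h_m(x+y)|+r_m|f_m(x+y)|}{(1+|y|/r_m)^{H/2}}.
\]

\begin{lem}\label{lem-X}
We have $\E\exp(X_m(x)^2/C)\le2$. Moreover,
\begin{equation}\label{eq-sup}
\E\sup_{|y|\le r_n}|h_{<n}(x+y)|^2\le Cr_n^{2H},\qquad
\E(\osc h)^2\le CL^{2H},
\end{equation}
where $\osc h=\max h-\min h$.
\end{lem}

\begin{proof}
For $r\le L$, there are at most $C(L/r)^2$ wave vectors with $|k|\le1/r$. By the
upper bound in \eqref{eq-spec}, the fields $r_m^{-H}h_m(x+r_m\,\cdot)$ and
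$s_m^{-1}f_m(x+r_m\,\cdot)$ have variance at most $C$, and so do their
derivatives of order at most two. By Sobolev imbedding, their suprema over a
unit square have $L^q(\Prob)$-norm at most $C\sqrt q$ for $q\ge2$. For
$q\ge6/H$ we may sum the weighted $q$-th powers over all unit squares, to get
$\|X_m(x)\|_q\le C\sqrt q$. This gives the first assertion. For $m<n$ and
$|y|\le r_n$, we have
\[
|h_m(x+y)|\le Cr_n^H\,2^{-(n-m)H/2}X_m(x).
\]
Summation over $m$ gives the first bound in \eqref{eq-sup}, and the second is
the case $n=N$.
\end{proof}

\subsection{The reference problem}
For $j\le n_*$ and $\tau\ge s_j$, let $g^*_{j,\tau}$ and $p^*_{j,\tau}$ be the
gap and the pressure for the surface $h_{<j}$ under the applied pressure $\tau$.
These fields are stationary, and their law depends only on $H$, $j$, $\tau$,
and $L$.

\begin{lem}\label{lem-ref}
We have $\E g^*_{j,\tau}(0)\le Cr_j^H$. If $F$ is Lipschitz and $j,\tau$ are
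fixed, then $\E F(p^*_{j,\tau}(0))$ converges as $L\to+\infty$.
\end{lem}

\begin{proof}
Let $v$ be the convolution of $x\mapsto\sup_{|y|\le r_j}|h_{<j}(x+y)|$ with a
standard mollifier of radius $r_j$. Then $v$ is smooth and stationary, and
$v\ge h_{<j}$. By \eqref{eq-sup}, $\E v^2\le Cr_j^{2H}$ and
$\E|\nabla v|^2\le Cr_j^{2H-2}$. Let $\tilde g$ be the gap for the surface $v$
under the pressure $\tau$. The last condition in \eqref{eq-contact} gives
\[
\tau\int_\T\tilde g=-\int_\T\tilde g\Lambda v-\int_\T\tilde g\Lambda\tilde g
\le\frac14\int_\T v\Lambda v\le\frac14\|v\|_{L^2}\|\nabla v\|_{L^2},
\]
so that $\E\tilde g(0)\le Cr_j^{2H-1}/\tau\le Cr_j^H$. By Lemma \ref{lem-env},
$h_{<j}+g^*_{j,\tau}\le v+\tilde g$, and the first assertion follows.

As $L\to+\infty$, the field $\Lambda h_{<j}$ converges in law in the topology of
locally uniform convergence. Indeed, its covariance is a Riemann sum, and its
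derivatives have bounded variances. Given periods $L_i\to+\infty$, we use
Skorokhod's theorem to realize the fields $f^i=\tau+\Lambda h_{<j}$ so that they
converge almost surely. As their variances are bounded, $\E|f^i(x)-f^l(x)|\to0$
boundedly as $i,l\to+\infty$. Let $p^i$ be the corresponding pressures, and let
$F$ be $1$-Lipschitz. By stationarity and Lemma \ref{lem-stab},
\[
|\E F(p^i(0))-\E F(p^l(0))|\le\E P_r|p^i-p^l|(0)
\le\E P_r|f^i-f^l|(0)+Cr_j^H/r.
\]
We let first $i,l\to+\infty$, and then $r\to+\infty$.
\end{proof}

\subsection{A point chosen according to the pressure}
On pairs $(h,x)$, $x\in\T$, we consider the probability measures
\[
\diff\Q_0:=\diff\Prob(h)\,\frac{\diff x}{L^2},\qquad
\diff\Q:=\frac{p(x)}t\,\diff\Q_0.
\]
Under $\Q$, the point $x$ lies in $K$ almost surely, and the surface $h$ still
has the law $\Prob$.

For $0\le n\le N$, we divide $\T$ into dyadic squares of side $2^{n-N}L$, the
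\emph{$n$-squares}. Their side lies between $r_n/2$ and $r_n$. Let $R_n$ be the
$n$-square which contains $x$, and let $z_n$ be its center. Let $\calG_n$ be the
$\sigma$-algebra generated by $R_n$ and the octaves $h_m$, $m\ge n$. These
$\sigma$-algebras decrease with $n$, and $\calG_N$ is trivial. On $\calG_n$, the
density of $\Q$ with respect to $\Q_0$ is $\pi_n/t$, where
\[
\pi_n:=\E_n\avg_{R_n}p,
\]
and $\avg_R$ denotes the mean value over $R$. The influence of the coarse scales
is measured by the $\calG_n$-measurable variable
\begin{equation}\label{eq-V}
V_n:=1+\frac{\E_n\osc h}{L^H}+\frac{P_{r_n}|f_{\ge n}|(z_n)}{s_n}
+\frac{\E_nP_{r_n}g(z_n)}{r_n^H}.
\end{equation}
Since $\avg_{R_n}p\le CP_{r_n}p(z_n)$ and $\E_nf=f_{\ge n}$, Lemma
\ref{lem-avg} gives
\begin{equation}\label{eq-piup}
\pi_n\le Cs_nV_n.
\end{equation}

\section{Regeneration}\label{sec-regen}

\subsection{The effect of a bump}
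Throughout this section we condition on $\calG_n$. Thus $R_n$ and the octaves
$h_m$, $m\ge n$, are fixed, and $V_n$ is a number. We write $p^\psi$ and
$g^\psi$ for the pressure and the gap for the surface $h+\psi$ under the
pressure $t$. The Cameron--Martin norm of
$\psi=\sum\hat\psi(k)\e^{\mathrm ik\cdot x}$ is given by
$\|\psi\|_\CM^2=L^2\sum|\hat\psi(k)|^2/S(k)$.

\begin{lem}\label{lem-bump}
{\rm($0<\eta<1$)} There are an integer $D\ge1$ and a number $B\ge4(D+1)$, which
depend only on $\eta$, $H$, and $\delta$, with the following property. Let
$D\le n\le n_*$ and $j=n-D$, and let $R\subset R_n$ be a $j$-square. Then there
is a real function $\psi$, with spectrum in $\{1/r_n<|k|\le1/r_j\}$ and with
$\|\psi\|_\CM^2\le B/2$, such that
\[
\E_n\avg_R\big|p^{M\psi}-p^*_{j,Ms_j}\big|\le\tfrac12\eta Ms_j
\qquad\text{whenever}\quad BV_n\le M\le\frac{2L}{Br_n}.
\]
\end{lem}

\begin{proof}
We take $D=3d$, where $d$ will be large, and write $C_d$ for constants which may
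also depend on $d$. Let $z$ be the center of $R$, and put
\[
\tau:=Ms_j,\qquad\rho:=2^dr_j,\qquad r:=r_n=2^{3d}r_j .
\]
Fix a Schwartz function $\varphi\ge0$ on $\R^2$, with $\varphi(0)=1$, whose
Fourier transform is supported in the unit disk. Let $\phi$ be the periodization
of $\tau\varphi((\cdot-z)/\rho)$. Its Fourier coefficients are at most
$C\tau\rho^2/L^2$ in modulus. We split $\phi$ according to whether $k=0$,
$0<|k|\le1/r$, or $1/r<|k|\le1/\rho$:
\[
\phi=\theta t+\Lambda\psi_0+M\Lambda\psi.
\]
The functions $\psi_0$ and $\psi$ have mean zero, and $\psi$ does not depend on
$M$. Since $1/r\ge k_0$, we have $S(k)=|k|^{-2-2H}$ on the spectrum of $\psi$.
By counting wave vectors, we find that
\begin{equation}\label{eq-parts}
\|\psi\|_\CM^2\le Cs_j^2\rho^{2-2H}\le C_d,\qquad
|\psi_0|\le\frac{C\tau\rho^2}r,\qquad
|\phi-M\Lambda\psi|\le\frac{C\tau\rho^2}{r^2}.
\end{equation}
By \eqref{eq-tL} and the upper bound on $M$,
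\begin{equation}\label{eq-theta}
0\le\theta\le\frac{C\tau\rho^2}{L^{1+H}}\le C_d\frac{Mr}L\le1,
\end{equation}
provided $B$ is large in terms of $d$.

We first check that the bump does not open the gap much. The function
\[
\tilde g:=(1-\theta)g+\theta(\max h-h)+\psi_0-\min\psi_0
\]
is nonnegative, and
\[
t+\Lambda(h+M\psi+\tilde g)=(1-\theta)p+\phi\ge0.
\]
By Lemma \ref{lem-env}, $g^{M\psi}\le\tilde g\le g+\theta\osc h+C\tau\rho^2/r$.
The kernels satisfy $P_{r_j}(\cdot-z)\le C_dP_r(\cdot-z_n)$, and we have
$\rho^2/(rr_j)=2^{-d}$ and $r/L\le1/M$. So, by \eqref{eq-V} and
\eqref{eq-theta},
\begin{equation}\label{eq-gapsmall}
\frac1{r_j}\E_nP_{r_j}g^{M\psi}(z)
\le C_ds_jV_n+C_d\tau\frac rLV_n+C2^{-d}\tau
\le\tau\Big(C2^{-d}+C_d\frac{V_n}M\Big).
\end{equation}
For the reference problem, Lemma \ref{lem-ref} gives
$r_j^{-1}\E P_{r_j}g^*_{j,\tau}(z)\le Cs_j=C\tau/M$.

Next, the full contact pressures of the two problems differ by
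$f_{\ge j}+M\Lambda\psi-\tau$. We have $|\phi(z)-\tau|\le C\tau\rho/L$,
$|\phi|\le C\tau$, and $|\nabla\phi|\le C\tau/\rho$. With \eqref{eq-parts},
this gives
\[
|M\Lambda\psi(y)-\tau|\le C\tau\big\{2^{-2d}+(|y-z|/\rho)^{1/2}\big\},
\qquad y\in\R^2,
\]
and hence $P_{r_j}|M\Lambda\psi-\tau|(z)\le C2^{-d/2}\tau$. Moreover,
\[
\E_nP_{r_j}|f_{\ge j}|(z)\le C_ds_nV_n+C\sum_{j\le m<n}s_m\le C_d\tau V_n/M.
\]
We insert these estimates and \eqref{eq-gapsmall} into Lemma \ref{lem-stab}, and
get
\[
\E_n\avg_R\big|p^{M\psi}-p^*_{j,\tau}\big|
\le C\,\E_nP_{r_j}\big|p^{M\psi}-p^*_{j,\tau}\big|(z)
\le\tau\big(C2^{-d/2}+C_d/B\big).
\]
It remains to choose first $d$ and then $B$.
\end{proof}

\subsection{A Doeblin-type inequality}
The bump is a Cameron--Martin direction for the octaves between $j$ and $n$, so
the surface produces it at a cost which does not depend on the scale.

\begin{prop}\label{prop-regen}
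Let $\eta,D,B,n,j$ be as in Lemma \ref{lem-bump}, suppose that
$BV_n\le M\le L/(Br_n)$, and put $\tau=Ms_j$. Let $\Theta$ be a real
$2$-Lipschitz function with $\Theta(0)=0$, and put
$U:=\E_\Q[\Theta(p(x))/p(x)\,|\,\calG_j]$. Then
\[
\pi_n\,\E_\Q[U^2\,|\,\calG_n]\ge s_n\e^{-BM^2}
\bigg(\frac{|\E\Theta(p^*_{j,\tau}(0))|}\tau-\eta\bigg)_+^2 .
\]
As we have conditioned on $\calG_n$, both $M$ and $\Theta$ may depend on
$\calG_n$.
\end{prop}

\begin{proof}
Fix one of the $4^D$ $j$-squares $R\subset R_n$, and evaluate $\pi_j$ and $U$ at
$R_j=R$. Then $\pi_jU=\E_j\avg_R\Theta(p)$, and the left hand side is at least
$4^{-D}\E_n[\pi_jU^2]$. Let $Z$ be the Cameron--Martin density for the shift by
$M\psi$. It depends only on the octaves $h_m$ with $j\le m<n$. By Lemma
\ref{lem-bump} and the stationarity of the reference problem,
\[
|\E_n[Z\pi_jU]|=|\E_n\avg_R\Theta(p^{M\psi})|
\ge|\E\Theta(p^*_{j,\tau}(0))|-\eta\tau.
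\]
By the same lemma with $2M$ in place of $M$,
\[
\E_n[Z^2\pi_j]=\e^{M^2\|\psi\|_\CM^2}\,\E_n\avg_Rp^{2M\psi}
\le4\tau\e^{BM^2/2}.
\]
Now we use $(\E_n[Z\pi_jU])^2\le\E_n[\pi_jU^2]\,\E_n[Z^2\pi_j]$. The assertion
follows, since $\tau\ge s_n$ and $4^{D+1}\le\e^{BM^2/2}$.
\end{proof}

\begin{cor}\label{cor-pilow}
{\rm($D_0\le n\le n_*$)} If $D_0$ is the value of $D$ for $\eta=\frac12$, then
\[
\log\frac{s_n}{\pi_n}\le CV_n^2+\log^+\frac t{\pi_n}.
\]
\end{cor}

\begin{proof}
If $B^2V_n\le L/r_n$, we take $\Theta(p)=p$ and $M=BV_n$ in Proposition
\ref{prop-regen}, and get $\pi_n\ge\frac14s_n\exp(-B^3V_n^2)$. Otherwise,
\eqref{eq-tL} gives $s_n/t\le CL/r_n\le CV_n$.
\end{proof}

\section{Entropy and tightness}\label{sec-entr}

\subsection{The entropy of one octave}
We put
\[
e_n:=\E_\Q\log\pi_n,\qquad\epsilon_m:=e_m-e_{m+1},\qquad
\bar\epsilon_n:=\sum_{0\le m<N}2^{-\gamma|m-n|}\epsilon_m,
\]
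where $\gamma:=\min\{H/2,1-H\}$. These numbers are finite, since $p\le|f|$. By
the convexity of $s\log s$, we have $\epsilon_m\ge0$, and
\begin{equation}\label{eq-eends}
e_N=\log t,\qquad e_0\le\E_\Q\log p(x).
\end{equation}
Suppose $W$ is $\calG_m$-measurable, with
$\E_{\Q_0}[\e^W|\,\calG_{m+1}]\le2$. Then
$\E_\Q[\e^W\pi_{m+1}/\pi_m]\le2$, and Jensen's inequality gives
\begin{equation}\label{eq-entropy}
\E_\Q W\le\log2+\epsilon_m.
\end{equation}
With $X_m:=X_m(z_m)$, Lemma \ref{lem-X} therefore yields
\begin{equation}\label{eq-XQ}
\E_\Q X_m^2\le C(1+\epsilon_m).
\end{equation}

\begin{lem}\label{lem-V}
{\rm($0\le n\le n_*$)} We have $\E_\Q V_n^2\le C(1+\bar\epsilon_n)$.
\end{lem}

\begin{proof}
The term with $\osc h$ in \eqref{eq-V} does not involve $x$, so it is bounded in
$L^2(\Q)$ by \eqref{eq-sup}. Since $t\le s_n$, the next term is at most
$1+C\sum_{m\ge n}(s_m/s_n)X_m$.

We turn to the gap, and put $\Gamma:=P_{r_n}g(z_n)$. Almost surely under $\Q$,
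we have $x\in K$, and then Lemma \ref{lem-avg} gives
\[
\Gamma\le CP_{r_n}g(x)\le Ctr_n+C\sum_m\bigg|\int_0^{r_n}P_sf_m(x)\,\diff s\bigg|.
\]
For $m\ge n$, the modulus of the integral is at most $Cr_ns_mX_m$. For $m<n$,
the integral equals $h_m(x)-P_{r_n}h_m(x)$, whose modulus is at most
$Cr_m^H(r_n/r_m)^{H/2}X_m$. Hence
\[
r_n^{-H}\Gamma\le C+C\sum_m2^{-\gamma|m-n|}X_m .
\]
To pass to $\E_n\Gamma$, we write $\Gamma-\E_n\Gamma=\sum_{m<n}\Delta_m$, where
$\Delta_m:=\E_m\Gamma-\E_{m+1}\Gamma$ is $\calG_m$-measurable. Given
$\calG_{m+1}$, the point $z_n$ is fixed, and by Corollary \ref{cor-convex},
$\E_m\Gamma$ is a $2$-Lipschitz function of $h_m$ in the supremum norm. As
$h_m(y)$ has variance at most $Cr_m^{2H}$, it is a $Cr_m^H$-Lipschitz function
of the standard Gaussian coordinates of $h_m$. By Gaussian concentration,
\eqref{eq-entropy} applies to $W=\Delta_m^2/(Cr_m^{2H})$, so that
$\E_\Q\Delta_m^2\le Cr_m^{2H}(1+\epsilon_m)$. Together with \eqref{eq-XQ}, these
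estimates give
\[
\|V_n\|_{L^2(\Q)}\le C+C\sum_m2^{-\gamma|m-n|}(1+\epsilon_m)^{1/2},
\]
and we finish with the Cauchy--Schwarz inequality.
\end{proof}

\subsection{A uniform bound}
The entropy controls $V_n$, while $V_n$ controls $\pi_n$ from both sides. A
discrete maximum principle now bounds all three.

\begin{prop}\label{prop-tight}
We have $\epsilon_m\le C$ for all $m$, and $\E_\Q V_n^2\le C$ for
$0\le n\le n_*$. Moreover,
\begin{equation}\label{eq-meanp}
1/C\le\E_\Q\,p(x)\le\E_\Q f(x)\le C.
\end{equation}
\end{prop}

\begin{proof}
Put $\ell_n:=\log s_{\min\{n,n_*\}}-e_n$ for $0\le n\le N$, and
$\Omega:=\max\ell-\min\ell$. Then
\begin{equation}\label{eq-ell}
0\le\epsilon_m\le\ell_{m+1}-\ell_m+1\le\Omega+1.
\end{equation}
For $n\ge n_*$, we have $\ell_{n_*}\le\ell_n\le\ell_N\le C$, by \eqref{eq-nstar}
and \eqref{eq-eends}. For $n\le n_*$, \eqref{eq-piup} gives
$-\ell_n\le\log(C\,\E_\Q V_n)$. So, by Lemma \ref{lem-V},
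\begin{equation}\label{eq-min}
\min\ell\ge-C-\log(1+\Omega).
\end{equation}
Since $\E_\Q[t/\pi_n]\le1$, Corollary \ref{cor-pilow} and Lemma \ref{lem-V} give
\begin{equation}\label{eq-ellup}
\ell_n\le C(1+\bar\epsilon_n),\qquad D_0\le n\le n_*.
\end{equation}
Let $\ell$ attain its maximum at $n_0$. By \eqref{eq-ell},
\[
\ell_m\ge\max\ell-(m-n_0)\quad\text{and hence}\quad\epsilon_m\le m-n_0+1,
\qquad m\ge n_0.
\]
Let $b\ge D_0$ be an integer. If $n_0+b>n_*$, then
$\max\ell\le b+\ell_{\max\{n_0,n_*\}}\le b+C$. Otherwise, we apply
\eqref{eq-ellup} at $n=n_0+b$, where
$\bar\epsilon_n\le Cb+C2^{-\gamma b}(1+\Omega)$. In both cases,
\[
\max\ell\le Cb+C2^{-\gamma b}\Omega .
\]
We fix $b$ so that the last term is at most $\Omega/2$. With \eqref{eq-min}, we
get $\Omega\le C+\Omega/2+\log(1+\Omega)$. Hence $\Omega\le C$ and
$\max\ell\le C$. The first two assertions follow from \eqref{eq-ell} and Lemma
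\ref{lem-V}.

Finally, $\log\E_\Q\,p(x)\ge e_0=-\ell_0\ge-C$ by \eqref{eq-eends}. On the other
hand, $p(x)\le f(x)\le t+C\sum_ms_mX_m$ on $K$, and we apply \eqref{eq-XQ}.
\end{proof}

\subsection{Small pressures}
To pass from the pressure to the area, we need to know that little of the
contact set is under very small pressure. We use Pr\'ekopa's theorem \cite{Pr},
which says that the marginals of a log-concave function are log-concave.

\begin{lem}\label{lem-small}
We have $t/C\le A\le Ct$, and
\[
\Prob\big(0\in K,\ p(0)\le s\big)\le Cst,\qquad s>0.
\]
\end{lem}

\begin{proof}
The surface $h$ is a nondegenerate Gaussian vector in a finite-dimensional
space. By Corollary \ref{cor-convex}, $p(0)$ is concave and nonnegative on the
convex set $\{0\in K\}$. It does not vanish identically there, since
$\E p(0)=t$. It is therefore positive in the interior of the set, and the
boundary has probability $0$. So the function $G(s):=\Prob(p(0)>s)$ has
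$G(0)=A$, and by Pr\'ekopa's theorem it is log-concave on $[0,+\infty[$. In
particular,
\begin{equation}\label{eq-logc}
G(s')\le A\,\big(G(s)/A\big)^{s'/s},\qquad s'\ge s>0.
\end{equation}
Put $\lambda:=t/A$. By Markov's inequality, $G(\e\lambda)\le A/\e$, and then
\eqref{eq-logc} gives $\E p(0)^2\le CA\lambda^2=Ct\lambda$. By the
Cauchy--Schwarz inequality, $\E p(0)^2\ge t\lambda$. Since
$\E p(0)^2=t\,\E_\Q\,p(x)$, it follows from \eqref{eq-meanp} that
$1/C\le\lambda\le C$.

Next, we integrate \eqref{eq-logc}, to get $\lambda\le s+s/\log(A/G(s))$. For
$s\le\lambda/2$, this gives $1-G(s)/A\le\log(A/G(s))\le2s/\lambda$. The bound
$A-G(s)\le2sA/\lambda$ is trivial for larger $s$.
\end{proof}

\section{The proof of Archard's law}\label{sec-proof}

\subsection{Loss of memory}
We first treat Lipschitz functions of the pressure.

\begin{prop}\label{prop-lip}
Let $F$ be a real Lipschitz function with $F(0)=0$. There is a number $c_F$,
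which depends only on $F$ and $H$, such that $\E F(p(0))/t\to c_F$ in the
fractal limit. Moreover, for continuous $\chi$,
\[
\frac1{tL^2}\,\E\,\bigg|\int_\T\chi(x/L)\,
\big\{F(p(x))-c_F\,p(x)\big\}\,\diff x\bigg|\to0.
\]
\end{prop}

\begin{proof}
We may assume that $F$ is $1$-Lipschitz and that $|\chi|\le1$. The variables
\[
Y_n:=\E_\Q\big[F(p(x))/p(x)\,\big|\,\calG_n\big]
\]
form a reversed martingale, with $|Y_n|\le1$ and $\E_\Q Y_n=\E F(p(0))/t$.

Fix $\eta\in\,]0,1[$, and let $D,B$ be as in Lemma \ref{lem-bump}. By
Proposition \ref{prop-tight}, there is a number $T\ge1$, which depends only on
$\eta,H,\delta$, such that $\Q(V_n>T)\le\eta$ for all $n\le n_*$. We put $M=BT$,
and consider the indices $n=D,2D,\ldots,JD$, where $J$ will be chosen
independently of the system. For small $t$, we have $JD\le n_*$ and
$M\le L/(Br_{JD})$. Let
\[
a_n:=\frac{\E F(p^*_{j,\tau}(0))}\tau,\qquad\text{where}\quad
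j=n-D,\quad\tau=Ms_j.
\]
Then $|a_n|\le1$. On the event $\{V_n\le T\}$, we apply Proposition
\ref{prop-regen} with $\Theta(p)=F(p)-Y_np$, for which $U=Y_{n-D}-Y_n$. In view
of \eqref{eq-piup}, we get
\[
\E_\Q\big[(Y_{n-D}-Y_n)^2\,\big|\,\calG_n\big]\ge
\beta\,\big(|a_n-Y_n|-\eta\big)_+^2,\qquad\beta:=\frac{\e^{-BM^2}}{CT}.
\]
The increments $Y_{n-D}-Y_n$ are orthogonal in $L^2(\Q)$, so their squared norms
add up to at most $1$. By the Cauchy--Schwarz inequality,
\[
\frac1J\sum_n\E_\Q|Y_n-a_n|\le3\eta+(\beta J)^{-1/2}\le4\eta,
\]
if we choose $J\ge1/(\beta\eta^2)$. We put $n_1:=JD$ and
$\bar a:=J^{-1}\sum_na_n$. By conditioning on $\calG_{n_1}$, we obtain
\begin{equation}\label{eq-memory}
\E_\Q|Y_{n_1}-\bar a|\le4\eta.
\end{equation}
The number $\bar a$ depends on the system only through $L$, and by Lemma
\ref{lem-ref} it converges as $L\to+\infty$. So the upper and lower limits of
$\E F(p(0))/t$ differ by at most $8\eta$. As $\eta$ is arbitrary, the limit
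$c_F$ exists. It does not depend on $\delta$, because the classes of
$\delta$-admissible systems are nested. Moreover, \eqref{eq-memory} now gives
$\limsup\E_\Q|Y_{n_1}-c_F|\le8\eta$.

Let $I$ denote the integral in the second assertion. The oscillation of
$\chi(\cdot/L)$ on the $n_1$-squares tends to $0$ uniformly, and
$|F(p)-c_Fp|\le2p$. Hence
\[
\E|\E_{n_1}I|\le tL^2\big\{\E_\Q|Y_{n_1}-c_F|+\mathrm o(1)\big\}.
\]
If $h$ is changed by a function $\psi$ with spectrum in
$\{1/r_{n_1}<|k|\le1\}$, then by Lemma \ref{lem-stab}, $I$ changes by at most
\[
2\|\Lambda\psi\|_{L^1(\T)}\le2L\|\Lambda\psi\|_{L^2(\T)}
\le2Lr_{n_1}^H\|\psi\|_\CM.
\]
The Gaussian Poincar\'e inequality gives $\E|I-\E_{n_1}I|\le2Lr_{n_1}^H$, which
is $\mathrm o(tL^2)$ by \eqref{eq-tL}. Thus $\limsup\E|I|/(tL^2)\le8\eta$, and
we let $\eta\to0$.
\end{proof}

\subsection{The proof of Theorem \ref{thm-area}}
For $s>0$, put $F_s(p):=\min\{p/s,1\}$. By Lemma \ref{lem-small},
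\begin{equation}\label{eq-approx}
\E\big|1_K(0)-F_s(p(0))\big|\le Cst.
\end{equation}
We apply Proposition \ref{prop-lip} to $F_s$ and let $s\to0$. It follows that
$A/t$ converges to $a:=\lim_{s\to0}c_{F_s}$, and $0<a<+\infty$ by Lemma
\ref{lem-small}. We put $\kappa_H:=E^*\sigma_Ha$. The local statement
\eqref{eq-local} follows in the same way from \eqref{eq-approx}, stationarity,
and the second part of Proposition \ref{prop-lip}.
\qed

\subsection{The proof of Theorem \ref{thm-law}}
The conditional laws of $p(0)$ given $0\in K$ are tight on $]0,+\infty[$, by
Lemma \ref{lem-small}. For Lipschitz $F$ with $F(0)=0$, the conditional
expectation $\E F(p(0))/A$ converges to $c_F/a$. Since $\sigma\to\sigma_H$, the
weak convergence follows.

By Corollary \ref{cor-convex}, $p(0)$ is a log-concave function of $h$. By the
Cameron--Martin formula and Pr\'ekopa's theorem,
\[
\xi\mapsto\e^{-\xi^2\sigma^2/2}\,\E\big[p(0)\e^{\xi f(0)}\big]
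\]
is log-concave. At $\xi=0$ its value is $t$, and its logarithmic derivative is
$\E_\Q f(x)\le C$. Since $p\le f$ on $K$, we get
$\E[p(0)\e^{\xi p(0)}]\le t\exp(C\xi+\xi^2\sigma^2/2)$ for $\xi\ge0$. The choice
$\xi=s/\sigma$ gives
\[
\Prob\big(p(0)>\sigma s\,\big|\,0\in K\big)
\le\frac t{A\sigma s}\exp\Big(-\frac{s^2}2+\frac{Cs}\sigma\Big).
\]
We pass to the limit with $\delta=1$, and obtain the tail bound for $s\ge1$. For
$s<1$, it is trivial once $C_H\ge\frac12$.
\qed

\subsection{The proof of Corollary \ref{cor-sample}}
Suppose first that $w=0$. Lemma \ref{lem-X} uses only the upper bound on $S$.
After rescaling, it shows that the part of $h$ with wave vectors in any
symmetric subset of $\{2^i<|k|\le2^{i+1}\}$ has expected supremum norm at most
$C2^{-iH/2}$. So $h^\zeta$ converges uniformly in probability, and by Corollary
\ref{cor-convex}, so do the solutions $u_\zeta$. The measures
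$p_\zeta\diff x=(t+\Lambda u_\zeta)\diff x$ then converge as distributions. They
are positive and have fixed mass, so they converge weakly to a measure $\mu$.

The rescaled surface $\zeta^Hh^\zeta(\cdot/\zeta)$ satisfies \eqref{eq-spec},
with $L=2\pi\zeta$ and $k_0=1/\zeta$. Slopes and pressures are both multiplied
by $\zeta^{H-1}=k_0^{1-H}$. For large $\zeta$, the rescaled system is therefore
admissible, with $\delta$ equal to the given applied pressure, and the second
limit follows from \eqref{eq-local}.

In general, we may assume that $w$ has mean zero. The law of $w+h$ is then
absolutely continuous with respect to that of $h$, and
$w+h^\zeta=(w+h)^\zeta$ for large $\zeta$. Convergence in probability is
preserved under an absolutely continuous change of measure.
\qed

\begin{thebibliography}{99}

\bibitem{Ar} J. F. Archard, \emph{Elastic deformation and the laws of friction}.
Proc. Roy. Soc. London A \textbf{243} (1957), 190--205.

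\bibitem{Bo} V. I. Bogachev, \emph{Gaussian measures}. Amer. Math. Soc.,
Providence, 1998.

\bibitem{BS} H. Brezis, W. A. Strauss, \emph{Semi-linear second-order elliptic
equations in $L^1$}. J. Math. Soc. Japan \textbf{25} (1973), 565--590.

\bibitem{BGT} A. W. Bush, R. D. Gibson, T. R. Thomas, \emph{The elastic contact
of a rough surface}. Wear \textbf{35} (1975), 87--111.

\bibitem{Ca} L. A. Caffarelli, \emph{Further regularity for the Signorini
problem}. Comm. Partial Differential Equations \textbf{4} (1979), 1067--1075.

\bibitem{CM} C. Campa\~n\'a, M. H. M\"user, \emph{Contact mechanics of real vs.
randomly rough surfaces: a Green's function molecular dynamics study}. Europhys.
Lett. \textbf{77} (2007), 38005.

\bibitem{CDBJ} M. Ciavarella, G. Demelio, J. R. Barber, Y. H. Jang, \emph{Linear
elastic contact of the Weierstrass profile}. Proc. Roy. Soc. London A
\textbf{456} (2000), 387--405.

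\bibitem{DPM} W. B. Dapp, N. Prodanov, M. H. M\"user, \emph{Systematic analysis
of Persson's contact mechanics theory of randomly rough elastic surfaces}.
J. Phys. Condens. Matter \textbf{26} (2014), 355002.

\bibitem{GW} J. A. Greenwood, J. B. P. Williamson, \emph{Contact of nominally
flat surfaces}. Proc. Roy. Soc. London A \textbf{295} (1966), 300--319.

\bibitem{HM} H. Hedenmalm, N. Makarov, \emph{Coulomb gas ensembles and Laplacian
growth}. Proc. London Math. Soc. \textbf{106} (2013), 859--907.

\bibitem{HPMR} S. Hyun, L. Pei, J.-F. Molinari, M. O. Robbins,
\emph{Finite-element analysis of contact between elastic self-affine surfaces}.
Phys. Rev. E \textbf{70} (2004), 026117.

\bibitem{KP} J.-P. Kahane, J. Peyri\`ere, \emph{Sur certaines martingales de
Benoit Mandelbrot}. Adv. Math. \textbf{22} (1976), 131--145.

\bibitem{KS} D. Kinderlehrer, G. Stampacchia, \emph{An introduction to
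variational inequalities and their applications}. Academic Press, New York,
1980.

\bibitem{Pe} B. N. J. Persson, \emph{Theory of rubber friction and contact
mechanics}. J. Chem. Phys. \textbf{115} (2001), 3840--3861.

\bibitem{Pr} A. Pr\'ekopa, \emph{On logarithmic concave measures and functions}.
Acta Sci. Math. (Szeged) \textbf{34} (1973), 335--343.

\bibitem{PDM} N. Prodanov, W. B. Dapp, M. H. M\"user, \emph{On the contact area
and mean gap of rough, elastic contacts: dimensional analysis, numerical
corrections and reference data}. Tribol. Lett. \textbf{53} (2014), 433--448.

\bibitem{YAM} V. A. Yastrebov, G. Anciaux, J.-F. Molinari, \emph{The role of the
roughness spectral breadth in elastic contact of rough surfaces}. J. Mech. Phys.
Solids \textbf{107} (2017), 469--493.

\bibitem{Bu} \emph{Contact of rough solids beyond the hard wall: pressure, gap
and adhesion from a Burgers equation}. Preprint, arXiv:2612.42990.

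\bibitem{Ko} \emph{Endorsing and extending the Kolmogorov approach to randomly
rough contacts: distributions and spatial correlations of gap, stress, and
displacement}. Preprint, arXiv:2612.43834.

\end{thebibliography}
\end{document}
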